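\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{rmk}{Remark}

\def\P{\mathcal{P}}
\def\Pr{\mathbb{P}}
\def\Ex{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Bin}{Bin}

\begin{document}

\title[Arbitrary side length, dimension and threshold]{Bootstrap percolation with arbitrary side length, dimension and threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In $r$-neighbour bootstrap percolation, the vertices of a graph are initially infected independently with probability $p$, and a vertex becomes infected as soon as $r$ of its neighbours are. Balogh, Bollob\'as and Morris asked for the critical probability $p_c([n]^d,r)$, at which the whole grid $[n]^d$ becomes likely to be infected, when $n$, $d$ and $r$ vary in an arbitrary way. Answers are known when $d$ is fixed, when $r = 2$ and $d \gg \log n$, and for certain thresholds that grow at least as fast as a power of $d$.

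Here we determine $\log p_c([n]^d,r)$ up to an absolute constant factor, for all $n \ge 2$ and all $2 \le r \le d/2$. Writing $G^{(j)}$ for the $j$th iterate of $G(y) = d \log(1 + \sqrt{y}/d)$, we prove that
$$\log \frac{1}{p_c([n]^d,r)} \; = \; \Theta\left( G^{(r-1)}(d \log n) \,+\, \log \frac{d}{\max\{ r - \log^* n, \, 1\}} \right).$$
For fixed $r$ there are thus $r$ distinct regimes, with the hypercube at one end and fixed dimension at the other. On the hypercube, the critical probability becomes polynomial in $d$ at $r = \log_2(\log d / \log\log d) + O(1)$.
\end{abstract}

\maketitle

\section{Introduction}

Bootstrap percolation, which goes back to Chalupa, Leath and Reich~\cite{CLR}, is the following model for the spread of an infection on a graph. A set $A$ of vertices is infected at the start, every vertex with at least $r$ infected neighbours becomes infected, and no vertex recovers. We write $[A]_r$ for the set of vertices that are eventually infected, and say that $A$ \emph{percolates} if this is the whole vertex set. When $A$ contains each vertex of $[n]^d$ independently with probability $p$, the \emph{critical probability} is
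$$p_c([n]^d,r) \; := \; \inf\big\{ p \,:\, \Pr_p(A \text{ percolates}) \ge 1/2 \big\}.$$

For fixed $d \ge r \ge 2$ this quantity is well understood. Aizenman and Lebowitz~\cite{AL}, Cerf and Cirillo~\cite{CC} and Cerf and Manzo~\cite{CM} showed that it has order $(\log_{(r-1)} n)^{-(d-r+1)}$, where $\log_{(j)}$ is the $j$-fold iterated logarithm. The leading constant was found by Holroyd~\cite{Hol} for $d = 2$, by Balogh, Bollob\'as and Morris~\cite{BBM3} for $d = r = 3$, and by the same authors with Duminil-Copin~\cite{BBDM} in general.

Balogh, Bollob\'as and Morris~\cite{BBM} posed the problem of determining $p_c([n]^d,r)$ when all three parameters are free to vary. Building on work of Balogh and Bollob\'as~\cite{BB}, they solved it for $r = 2$ and $d \gg \log n$. For $r \ge 3$ even the hypercube was left open, and they conjectured that $p_c([2]^d,r) = \exp(-\Theta(d^{1/2^{r-1}}))$ for each fixed $r$. The extremal problem accompanying this conjecture was solved by Morrison and Noel~\cite{MN}, and Hambardzumyan, Hatami and Qian~\cite{HHQ} gave a second proof using polynomials.

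Much more is known when the threshold is large. The majority rule was studied in~\cite{maj,CEGK}, and Zhu~\cite{Zhu} found the first two terms of $p_c([2]^d,r)$ when $r = d^{a+o(1)}$ with $0 < a < 1$. Koval and Peres~\cite{KP} determined $p_c([n]^d,d)$ up to an additive $o(1)$ as $d \to \infty$, for all $n \ge d$.

In this paper we solve the general problem for every $r \le d/2$, up to a constant factor in the exponent. Logarithms are natural, and $\log^* n$ is the least $j$ with $\log_{(j)} n \le 1$. Let
$$G(y) \; := \; d \log\left( 1 + \frac{\sqrt{y}}{d} \right),$$
write $G^{(j)}$ for the $j$th iterate of $G$, and set
$$\Lambda \; := \; G^{(r-1)}(d \log n) \qquad \text{and} \qquad \sigma \; := \; \max\big\{ r - \log^* n, \, 1 \big\}.$$

\begin{thm}\label{main}
There are absolute constants $C > c > 0$ such that
$$c \left( \Lambda + \log \frac{d}{\sigma} \right) \; \le \; \log \frac{1}{p_c([n]^d,r)} \; \le \; C \left( \Lambda + \log \frac{d}{\sigma} \right)$$
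for all integers $n \ge 2$ and $2 \le r \le d/2$.
\end{thm}

The term $\log(d/\sigma)$ describes infection by the typical neighbourhood of a vertex, and $\Lambda$ describes infection by rare droplets. To see where $G$ comes from, suppose that a droplet for the $s$-neighbour process has probability $e^{-K_s}$. In the $(s+1)$-neighbour process, a box grows freely once its faces have volume $e^{K_s}$. Reaching this size takes about $d(e^{K_s/d} - 1)$ layers, each of which has to be paid for. This suggests that $G(K_{s+1})$ has order $K_s$, where $K_1 = \log(1/p)$, and that percolation occurs when $K_r \le d \log n$.

The function $G$ behaves like a square root below $d^2$ and like a logarithm above it. For fixed $r$ this produces $r$ different regimes.

\begin{cor}\label{fixedr}
Fix $r \ge 2$ and $1 \le j \le r$, and let $d \ge 2r$. Suppose that $\log_{(j-1)} n \ge d^2$ if $j > 1$, and that $\log_{(j)} n \le d$ if $j < r$. Then
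$$p_c([n]^d,r) \; = \; \exp\Big( - \Theta\Big( \big( d \log_{(j)} n \big)^{1/2^{r-j}} \Big) \Big).$$
\end{cor}

For example, when $r = 3$ the exponent has order $(d \log n)^{1/4}$, then $(d \log\log n)^{1/2}$, and finally $d \log\log\log n$, as $n$ increases. The case $j = 1$ contains the conjecture from~\cite{BBM}, and the case $j = r$ agrees with the theorem of Cerf and Manzo. Since the constants in Theorem~\ref{main} do not depend on $r$, we can also follow the hypercube all the way from $r = 2$ to the majority rule.

\begin{cor}\label{cube}
Uniformly over $2 \le r \le d/2$,
$$p_c([2]^d,r) \; = \; \exp\Big( - \Theta\Big( d^{1/2^{r-1}} + \log(d/r) \Big) \Big).$$
In particular, $p_c([2]^d,r) \ge d^{-O(1)}$ if $2^{r-1} \ge \log d / \log\log d$, whereas $p_c([2]^d,r) \le d^{-\Omega(\log d)}$ if $2^{r} \le \log d / \log\log d$.
\end{cor}

\begin{rmk}
Our lower bounds on $p_c$ hold for all $r \le d$ (with $d \ge 4$). In particular, Proposition~\ref{mflower} gives $p_c \ge 1/400$ if $d$ is large, $d/2 < r \le d$ and $\log^* n \le d/4$. So in the range $r \le d$, the order of $\log(2/p_c)$ remains unknown only when $r > d/2$ and $n$ exceeds a tower of height about $d/4$. In the special cases treated by the papers above, their results are of course more precise than ours.
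\end{rmk}

The difficult part of Theorem~\ref{main} is the lower bound on $p_c$. Its main step is a bound on the probability of a large cluster, for which we need two definitions.

\begin{defn}
Given $A \subset \ZZ^d$ and $s \ge 1$, an \emph{$s$-cluster} is a finite, non-empty, connected set $S \subset \ZZ^d$ which can be ordered so that each vertex of $S \setminus A$ has at least $s$ earlier neighbours in $S$.

A random set $A \subset \ZZ^d$ is \emph{$L$-sparse} if $\Pr(W \subset A) \le e^{-L|W|}$ whenever $|W| \le d^6$, and the restrictions of $A$ to sets at pairwise distance at least $3$ are mutually independent.
\end{defn}

\begin{thm}\label{clusters}
There is an absolute constant $C_0$ with the following property. If $d \ge 4$ and $L \ge C_0 \log d$, then there are numbers $L = K_1 < \dots < K_T$, with $K_T \ge 100 d \log d$ and
\begin{equation}\label{Kgrowth}
K_j \; \le \; 1000^{(j+1)^2} \, G(K_{j+1}) \qquad (1 \le j < T),
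\end{equation}
such that for every $L$-sparse set, every box $Q$, and all $1 \le s \le T$ and $R \ge 1$,
$$\Pr\big( Q \textup{ contains an $s$-cluster of diameter at least } R \big) \; \le \; |Q| \exp\big( - \min\{ LR/10, \, K_s \} \big).$$
\end{thm}

The usual methods do not reach these scales. When $s \ge 3$, a long thin cluster is far more likely than a full box of the same diameter, so we cannot afford to replace clusters by boxes. Moreover, the critical droplets may have all sides of length at most two, and then there are no slabs to cross, as there are in~\cite{CC,CM}. Instead, we use the polynomials of~\cite{HHQ} to enclose an arbitrary small set in a closed \emph{hull}, chosen so that few vertices outside it are close to being infected. A hull can then grow only by meeting something rare in one of a few places, and a union bound becomes possible.

In Section~\ref{toolsec} we collect our tools and state a technical lemma, and in Section~\ref{mainsec} we prove Theorem~\ref{clusters}. The upper and lower bounds on $p_c$ are proved in Sections~\ref{uppersec} and~\ref{lowersec}, and Section~\ref{probsec} lists some open problems. The technical lemma is proved in Appendix~A.

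\section{Tools and notation}\label{toolsec}

We assume throughout that $d \ge 4$, and implicit constants are absolute unless we say otherwise. Distances and diameters refer to the $\ell_1$-norm, and the \emph{width} of a set is its diameter in the $\ell_\infty$-norm. A \emph{box} is a product of finite intervals of integers, and $\Omega(W)$ is the smallest box containing $W$. A set $Z \subset \ZZ^d$ is \emph{$s$-closed} if every vertex outside $Z$ has fewer than $s$ neighbours in $Z$.

Every $s$-cluster meets $A$, and is also an $s'$-cluster for $1 \le s' \le s$. If $A$ percolates in $[n]^d$ with threshold $r$, then $[n]^d$ is an $r$-cluster. The next fact is immediate from the definition.

\begin{obs}\label{restrict}
Let $I$ be an initial segment of the ordering of an $s$-cluster, let $Z \subset \ZZ^d$, and let $D$ be a component of $I \setminus Z$. If each vertex of $D$ has at most $i < s$ neighbours in $Z$, then $D$ is an $(s-i)$-cluster.
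\end{obs}

The function $G$ is an increasing bijection of $[0,\infty)$. By the concavity of $\log(1+x)$,
\begin{equation}\label{Gbasic}
G(y) \le \sqrt{y} \qquad \text{and} \qquad G^{(j)}(\lambda y) \le \lambda^{1/2^j} G^{(j)}(y) \quad \text{for all } \lambda \ge 1.
\end{equation}
It is also easy to check that
\begin{equation}\label{Granges}
G(y) \ge \frac{\sqrt{y}}{2} \;\; (y \le d^2), \qquad G(dz) \le d \log z \;\; (z \ge 2), \qquad G(dz) \ge \frac{d \log z}{4} \;\; (z \ge d^2).
\end{equation}
The following lemma shows that even a large loss at a late step of the recursion does little harm. It is the reason that our constants do not depend on $r$.

\begin{lemma}\label{stable}
Let $K_1,\dots,K_r > 0$ and $\lambda_1,\dots,\lambda_{r-1} \ge 1$, and set $\lambda = \prod_j \lambda_j^{1/2^{j-1}}$.
\begin{itemize}
\item[$(a)$] If $K_j \le \lambda_j G(K_{j+1})$ for all $j < r$, then $K_1 \le \lambda \, G^{(r-1)}(K_r)$.
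\item[$(b)$] If $G(K_{j+1}) \le \lambda_j K_j$ for all $j < r$, then $G^{(r-1)}(K_r) \le \lambda K_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply $G^{(j-1)}$ to the $j$th inequality, use~\eqref{Gbasic}, and multiply over $j$.
\end{proof}

We next introduce the polynomials. Fix a box $\Omega$. A \emph{wall} of $\Omega$ is a pair $h = (i,z)$ such that the $i$th side of $\Omega$ contains $z$ and $z+1$. We set $\chi_h(x) = 1$ if $x_i > z$, and $\chi_h(x) = 0$ otherwise. Assign distinct real numbers $c_h$ to the walls. Let $\P_1$ be the real vector space of functions $\Omega \to \RR[t]$ spanned by
$$1, \qquad t, \qquad \text{and} \qquad (t - c_h)\chi_h \;\; \text{ for all walls } h,$$
and let $\P_j$ be spanned by the products of $j$ members of $\P_1$. Note that $\P_j \subset \P_{j+1}$. The next observation is the idea behind the method of~\cite{HHQ}; see also~\cite{BBLN}.

\begin{obs}\label{roots}
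If $f \in \P_j$ vanishes at $j+1$ neighbours of $x \in \Omega$, then $f(x) = 0$.
\end{obs}

\begin{proof}
If the edge $xy$ crosses the wall $h$, then the polynomials $f(x)$ and $f(y)$ agree at $t = c_h$. The edges at $x$ cross distinct walls, so $f(x)$ has $j+1$ roots. But its degree is at most $j$.
\end{proof}

Let $X \subset \Omega$, and let $V$ be a finite-dimensional real vector space of functions $X \to \RR[t]$. For a subspace $U$, let $\supp U$ be the set of vertices at which some member of $U$ is non-zero. We say that $V$ is \emph{$N$-spread} if $|\supp U| \ge N \dim U$ for every subspace $U \subset V$. We write $V^+$ for the span of the products $fg$ on $X$, where $f \in V$ and $g \in \P_1$.

Our technical lemma says that $V^+$ is much larger than $V$ when $V$ is well spread. It is in the spirit of the theorems of Macaulay and Kruskal--Katona; for related bounds on the size of a set in terms of its Hilbert function, see Nie and Wang~\cite{NW}.

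\begin{lemma}\label{tech}
Let $\nu, J \ge 1$. If $V$ is $e^\nu$-spread and $\dim V \le \nu^J$, then
$$\dim V^+ \; \ge \; \max\left\{ 1, \, \frac{\nu}{1000 J^2} \right\} \dim V.$$
\end{lemma}

Any space can be made spread by deleting a few vertices.

\begin{lemma}\label{prune}
For every $Y \subset X$ and $N > 0$ there is a subspace $U \subset V$ such that $|Y \cap \supp U| \le N \dim U$, and such that, for $Y' = Y \setminus \supp U$, the restriction $V|_{Y'}$ is $N$-spread and the map $V \to V|_{Y'}$ has kernel $U$.
\end{lemma}

\begin{proof}
Choose $U$ to maximize $N \dim U - |Y \cap \supp U|$. The maximum is non-negative, and every subspace $U' \supset U$ satisfies $|Y' \cap \supp U'| \ge N(\dim U' - \dim U)$.
\end{proof}

\section{Small clusters}\label{mainsec}

In this section we prove Theorem~\ref{clusters}. We first construct the hulls, and use them to define a family of sets which we call witnesses. We then show that there are few witnesses, and that every large cluster contains a large one.

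\subsection{Hulls}

The next proposition is deterministic. When it is applied, the numbers $\nu_j$ will grow very quickly, so there will be far fewer vertices needing one more infected neighbour than vertices needing two, and so on.

\begin{prop}\label{hull}
Let $s \ge 2$, $J \ge 1$ and $1 \le \nu_2 \le \dots \le \nu_s$. Let $W \subset \ZZ^d$ be non-empty, and suppose that
$$s|W| \; \le \; a \; \le \; \nu_2^J \qquad \text{and} \qquad a \; \le \; d\big( e^{\nu_s/d} - 1 \big) \prod_{i=2}^{s-1} \frac{\nu_i}{1000J^2}.$$
Then there is an $s$-closed set $Z$, with $W \subset Z \subset \Omega(W)$ and $|Z| \le s a e^{\nu_s}$, such that for each $1 \le j \le s-1$, at most $2dsa e^{\nu_{j+1}}$ vertices outside $Z$ have $s - j$ or more neighbours in $Z$.
\end{prop}

\begin{proof}
We work in $\Omega = \Omega(W)$. For $X,Y \subset \Omega$, let $\rho_j(X \mid Y)$ be the dimension of the space of restrictions to $X$ of those functions in $\P_j$ which vanish on $Y$. This is non-increasing in $Y$, it is at most $(j+1)|X|$, and
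\begin{equation}\label{additive}
\rho_j(X \cup X' \mid Y) \; = \; \rho_j(X' \mid Y) + \rho_j(X \mid Y \cup X').
\end{equation}
Set $k_i = \max\{1, \nu_i/(1000J^2)\}$, and let $w_j = \prod_{i=2}^{s-j} k_i$, so that $w_{s-1} = 1$. Define the \emph{cost} of a chain
$$\emptyset = Y_0 \subset Y_1 \subset \dots \subset Y_{s-1} \subset \Omega, \qquad \text{with } W \subset Y_{s-1},$$
to be $\sum_{j=1}^{s-1} w_j \, \rho_j(Y_j \mid Y_{j-1})$. Choose a chain of minimum cost and, subject to this, with $\sum_j |Y_j|$ as large as possible. Its cost is at most $a$, as we see by comparing it with the chain in which $Y_{s-1} = W$ and the other sets are empty.

\medskip
\noindent\underline{Claim 1}: If $1 \le j \le s-1$ and $x \in \Omega \setminus Y_j$, then some $f \in \P_j$ vanishes on $Y_j$ but not at $x$. Hence $Y_j$ is $(j+1)$-closed.

\begin{proof}[Proof of Claim 1]
If there is no such $f$, add $x$ to each of $Y_j, \dots, Y_{s-1}$. The $j$th term of the cost is unchanged and the later terms do not increase, contrary to our choice. The second assertion follows from Observation~\ref{roots}, since a vertex outside $\Omega$ has at most one neighbour in $\Omega$.
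\end{proof}

\noindent\underline{Claim 2}: $|Y_{j+1} \setminus Y_j| \le a e^{\nu_{s-j}}$ for each $0 \le j \le s-2$.

\begin{proof}[Proof of Claim 2]
Suppose first that $j = 0$. The space $\P_1|_{Y_1}$ has dimension at most $a/w_1 \le d(e^{\nu_s/d} - 1)$. Choose a basis for it from among the generators of $\P_1$, and let $b_i$ be the number of walls in direction $i$ that appear in this basis. Since $\P_1$ separates the vertices of $\Omega$, these walls separate the vertices of $Y_1$. By the AM--GM inequality,
$$|Y_1| \; \le \; \prod_{i=1}^d (1 + b_i) \; \le \; \Big( 1 + \frac{a}{d w_1} \Big)^d \; \le \; e^{\nu_s}.$$

Now let $j \ge 1$, set $X = Y_{j+1} \setminus Y_j$, and let $V$ consist of the restrictions to $X$ of the functions in $\P_j$ that vanish on $Y_j$. Then $\dim V \le \rho_{j+1}(Y_{j+1} \mid Y_j) \le a$. Apply Lemma~\ref{prune} with $Y = X$ and $N = e^{\nu_{s-j}}$, to obtain a set $X' \subset X$ such that $|X \setminus X'| \le aN$ and $V' = V|_{X'}$ is $N$-spread. By Lemma~\ref{tech},
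$$\rho_{j+1}(X' \mid Y_j) \; \ge \; \dim (V')^+ \; \ge \; k_{s-j} \dim V' \; = \; \frac{w_j}{w_{j+1}} \, \rho_j(X' \mid Y_j).$$
By~\eqref{additive}, replacing $Y_j$ by $Y_j \cup X'$ changes the cost by
$$w_j \, \rho_j(X' \mid Y_j) - w_{j+1} \, \rho_{j+1}(X' \mid Y_j) \; \le \; 0.$$
Our choice of chain therefore forces $X' = \emptyset$, and so $|X| \le aN$.
\end{proof}

Take $Z = Y_{s-1}$. By Claim~2, $|Z \setminus Y_{s-j-1}| \le sa e^{\nu_{j+1}}$ for each $1 \le j \le s-1$, and the case $j = s-1$ is the required bound on $|Z|$. The set $Y_{s-j-1}$ is $(s-j)$-closed, so a vertex outside $Z$ with at least $s-j$ neighbours in $Z$ has a neighbour in $Z \setminus Y_{s-j-1}$. The proposition follows.
\end{proof}

\subsection{The scales}

Let $C_0$ be large, let $L \ge C_0 \log d$, and set $K_1 = L$. As long as $K_j < 100 d \log d$, define
$$\nu_{j+1} = 2^{-j-5} K_j, \qquad \xi_{j+1} = d\big( e^{\nu_{j+1}/d} - 1 \big), \qquad K_{j+1} = 1000^{-(j+1)^2} \xi_{j+1} K_j.$$
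Since $\xi_{j+1} \ge \nu_{j+1}$ and $L$ is large, it follows by induction that $K_{j+1} \ge K_j^{3/2}$. (Indeed, $K_j \ge L^{(3/2)^{j-1}}$ implies that $K_j^{1/2} \ge 2^{j+5} 1000^{(j+1)^2}$.) So the $\nu_j$ increase, and the construction stops at the first $T$ with $K_T \ge 100 d \log d$. Set
$$m_j = K_j / L \qquad \text{and} \qquad M_j = 100^j m_j,$$
and note that $m_1 = 1$.

The case $s = 1$ of Theorem~\ref{clusters} is trivial, since every cluster meets $A$. We therefore assume for the rest of this section that $T \ge 2$. This implies that $d > C_0/100$, so $d$ is large.

\begin{lemma}\label{scales}
Inequality~\eqref{Kgrowth} holds, and $2M_T \le d^6$. Moreover, if $2 \le s \le T$ and $1 \le |W| \le M_s$, then there is an $s$-closed set $Z$, with $W \subset Z \subset \Omega(W)$ and $|Z| \le e^{2\nu_s}$, such that for each $1 \le j \le s-1$, at most $e^{2\nu_{j+1}}$ vertices outside $Z$ have $s-j$ or more neighbours in $Z$.
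\end{lemma}

\begin{proof}
Since $u(e^u - 1) \ge (e^{u/2} - 1)^2$ for $u \ge 0$, we have $G(\xi_{j+1} K_j) \ge G(\xi_{j+1}\nu_{j+1}) \ge \nu_{j+1}/2$. Together with~\eqref{Gbasic}, this gives~\eqref{Kgrowth}.

As $d$ is large, $K_{T-1} \le d^{3/2}$. For $j \le T-2$ we thus have $K_j \le d$, and hence $\xi_{j+1} \le 2\nu_{j+1}$, $m_{j+1} \le \nu_{j+1} m_j$ and $K_{j+1} \le K_j^2$. Consequently, for $2 \le s \le T$,
$$m_{s-1} \le \prod_{i=2}^{s-1} \nu_i \qquad \text{and} \qquad K_{s-1} \le L^{2^{s-2}}.$$
Also $\xi_s \le K_{s-1}^3$. This is clear if $\nu_s \le d$, and if $d < \nu_s \le 2d \log d$ then $\xi_s \le d^3 \le K_{s-1}^3$.

Set $a = sM_s = s \, 100^s \, 1000^{-s^2} \xi_s m_{s-1}$ and $J = 2^{s+1}$. Since $\nu_2 = L/64 \ge \sqrt{L}$, we have
$$a \; \le \; K_{s-1}^4 \; \le \; \min\big\{ d^6, \, \nu_2^J \big\},$$
and in particular $2M_T \le d^6$. The remaining hypothesis of Proposition~\ref{hull} holds because $s \, 100^s (1000 J^2)^{s-2} \le 1000^{s^2}$. Finally, $2dsa \le 2d^{13} \le e^{\nu_2}$, so the proposition gives the stated bounds.
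\end{proof}

If $1 \le |W| \le M_T$, the \emph{level} of $W$ is the least $s \ge 2$ with $|W| \le M_s$. For this $s$, fix a set $Z(W)$ as in Lemma~\ref{scales}, making the choices so that they commute with translations. For $1 \le j \le T-1$, let
$$N_j(W) \; := \; \big\{ x \notin Z(W) \,:\, x \text{ has at least } \max\{s-j,1\} \text{ neighbours in } Z(W) \big\}.$$
These sets increase with $j$, and $|N_j(W)| \le e^{2\nu_{j+1}}$.

\subsection{Witnesses}

We shall build witnesses by repeated merging. This is in the tradition of the rectangles process~\cite{AL,Hol}, and of the multi-scale classification of random sets used by G\'acs~\cite{Gacs}. The point here is that a small set may attach itself only to a correspondingly small part of the boundary of a hull. Define
$$\Delta(m) \; := \; 1 + 7 \sum_{j=2}^{T-1} \Big( m_j \, \mathbf{1}\big[ m \ge 10^j m_j \big] + 10^j m_j \, \mathbf{1}\big[ m \ge M_j \big] \Big).$$

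\begin{defn}
The \emph{witnesses} form the smallest family of subsets of $\ZZ^d$ which contains the singletons and has the following property. If $W$ and $W'$ are disjoint witnesses with $|W'| \le |W| \le M_T$, and if
\begin{equation}\label{merge}
|W'| \ge m_j \qquad \text{and} \qquad \dist\big( Z(W'), N_j(W) \big) \le \Delta(|W'|)
\end{equation}
for some $1 \le j \le T-1$, then $W \cup W'$ is a witness.
\end{defn}

This family does not depend on $A$, and it is invariant under translations.

\begin{lemma}\label{count}
Up to translation, there are at most $e^{Lm/2}$ witnesses of size $m$. Each of them satisfies $\diam \Omega(W) \le 2.2m$.
\end{lemma}

\begin{proof}
Record the construction of a witness by an ordered binary tree with $m$ leaves, putting the smaller part second. There are at most $4^m$ such trees. For an internal node $v$, let $m(v)$ be the size of the smaller part merged at $v$. For any $y \ge 1$, at most $m/y$ nodes have $m(v) \ge y$; indeed, by induction there are at most $m/y - 1$ of them when $m \ge y$. Therefore
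\begin{equation}\label{Deltasum}
\sum_v \Delta\big( m(v) \big) \; \le \; m \Big( 1 + 14 \sum_{j \ge 2} 10^{-j} \Big) \; \le \; 1.2m.
\end{equation}
When~\eqref{merge} holds, the boxes $\Omega(W)$ and $\Omega(W')$ are within distance $\Delta(|W'|) + 1$. The diameter of $\Omega(W \cup W')$ exceeds the sum of their diameters by at most this amount, so the second assertion follows from~\eqref{Deltasum}.

Now fix the tree, and choose the witnesses at its nodes, up to translation, from the leaves upwards. At a node $v$ we may assume that the index $j$ in~\eqref{merge} is the largest $j \le T-1$ with $m_j \le m(v)$. Then $W'$ has level at most $j+1$, and so the number of possible positions of $W'$ relative to $W$ is at most
$$|N_j(W)| \cdot |Z(W')| \cdot (2d+1)^{\Delta(m(v))} \; \le \; e^{4\nu_{j+1}} (2d+1)^{\Delta(m(v))}.$$
At most $m/m_j$ nodes have index $j$, and $4\nu_{j+1}/m_j = 2^{-j-3}L$. The number of witnesses is thus at most $4^m e^{Lm/8} (2d+1)^{1.2m} \le e^{Lm/2}$.
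\end{proof}

\subsection{Every large cluster contains a large witness}

For a set of size $m$ and level $s$, let $\delta(m) = 0$ if $s = 2$, and let $\delta(m) = 4m_{s-1}$ if $s \ge 3$. In the latter case $m > M_{s-1}$, and so the definition of $\Delta$ gives
\begin{equation}\label{deltas}
\delta(m) + 1 \le \Delta(m), \qquad \text{and} \qquad \delta(m) + 7m_j \le \Delta(m) \;\; \text{ if } m \ge 10^j m_j,
\end{equation}
for each $2 \le j \le T-1$. The following lemma is deterministic.

\begin{lemma}\label{confine}
Let $2 \le s' \le T$, let $S$ be an $s'$-cluster, and let $W$ be a largest witness contained in $A \cap S$. If $|W| \le M_{s'}$, then every vertex of $S$ lies within distance $\delta(|W|)$ of $Z(W)$, and $\diam S \le 3|W|$.
\end{lemma}

\begin{proof}
We use induction on $|S|$. Let $s \le s'$ be the level of $W$, fix an ordering which shows that $S$ is an $s$-cluster, and write $Z = Z(W)$ and $N_j = N_j(W)$.

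A \emph{piece} is a component of $I \setminus Z$, where $I$ is an initial segment of $S$. The \emph{type} of a piece $D$ is $s - i$, where $i$ is the largest number of neighbours that a vertex of $D$ has in $Z$. Since $Z$ is $s$-closed, the type lies between $1$ and $s$. By Observation~\ref{restrict}, a piece of type $j$ is a $j$-cluster, and it meets $N_j$ if $j \le s-1$. Each piece is smaller than $S$, because $W \subset Z$.

Let $w(D)$ be the size of a largest witness in $A \cap D$, so that $1 \le w(D) \le |W|$. Call $D$ \emph{bad} if it has type $j \le s-1$ and $w(D) \ge m_j$. A piece of type $j$ that is not bad has $j \ge 2$ and $w(D) \le M_j$, so the induction hypothesis applies to it.

\medskip
\noindent\underline{Claim}: No piece is bad.

\begin{proof}[Proof of claim]
Let $D$ be a smallest bad piece, let $j$ be its type, and let $x$ be its last vertex. The components $D_1, \dots, D_q$ of $D \setminus \{x\}$ are pieces of type at least $j$. Each contains a neighbour of $x$, and none is bad. We shall find a witness $W' \subset A \cap D$ that satisfies~\eqref{merge}. Since $W'$ is disjoint from $W$ and no larger, $W \cup W'$ will then be a witness, contradicting the choice of $W$.

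\smallskip
\noindent Case 1: $j = 1$. No $D_i$ has type $1$, so $x \in N_1$. If $q = 0$ then $x \in A$, and we take $W' = \{x\}$. Otherwise, let $W'$ be a largest witness in $A \cap D_1$. By induction, $Z(W')$ is within distance $\delta(|W'|) + 1$ of $x$, and~\eqref{merge} follows from~\eqref{deltas}.

\smallskip
\noindent Case 2: $j \ge 2$, and $w(D_i) \ge 10^j m_j$ for some $i$. Either $x \in N_j$, or one of $D_1, \dots, D_q$ has type $j$. Such a piece meets $N_j$, and it has diameter at most $3m_j$ because it is not bad. In both cases $\dist(x,N_j) \le 3m_j + 1$. Let $W'$ be a largest witness in $A \cap D_i$. By induction and~\eqref{deltas},
$$\dist\big( Z(W'), N_j \big) \; \le \; \delta(|W'|) + 3m_j + 2 \; \le \; \Delta(|W'|).$$

\smallskip
\noindent Case 3: $j \ge 2$, and $w(D_i) < 10^j m_j$ for all $i$. By induction,
$$\diam D \; \le \; 6 \cdot 10^j m_j + 2 \; \le \; 7 \cdot 10^j m_j.$$
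Let $W'$ be a largest witness in $A \cap D$, so that $|W'| \ge m_j$, and recall that $D$ meets $N_j$. If $|W'| > M_j$, then $\dist(Z(W'),N_j) \le \diam D \le \Delta(|W'|)$. If $|W'| \le M_j$, then the induction hypothesis applies to the $j$-cluster $D$ itself, and gives $\dist(Z(W'),N_j) \le \delta(|W'|) \le \Delta(|W'|)$.
\end{proof}

Since $S$ is connected and meets $Z$, each component of $S \setminus Z$ is a piece containing a neighbour of $Z$, and so has type at most $s-1$. By the claim, there is no such component if $s = 2$, and each has diameter at most $3m_{s-1}$ if $s \ge 3$. Hence every vertex of $S$ is within distance $\delta(|W|)$ of $Z$. Finally, $Z \subset \Omega(W)$ and $\delta(|W|) \le |W|/100$, so Lemma~\ref{count} gives $\diam S \le 3|W|$.
\end{proof}

\subsection{Proof of Theorem~\ref{clusters}}

We proved~\eqref{Kgrowth} in Lemma~\ref{scales}. Let $2 \le s \le T$, and suppose that $Q$ contains an $s$-cluster of diameter at least $R$. By Lemma~\ref{confine}, the set $A \cap Q$ contains a witness of size at least $m := \min\{R/3, M_s\}$. Every witness has size at most $2M_T \le d^6$, so by Lemma~\ref{count} this has probability at most
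$$|Q| \sum_{i \ge m} e^{Li/2} e^{-Li} \; \le \; 2|Q| e^{-Lm/2} \; \le \; |Q| \exp\big( - \min\{ LR/10, \, K_s \} \big),$$
as required. \qed

\section{An upper bound for the critical probability}\label{uppersec}

In this section $2 \le r \le d/2$, and vertices belong to $A$ independently with probability $p$. We grow boxes one face at a time, as in~\cite{AL,Sch,BB}, taking care that our estimates are uniform. A box $Q \subset \ZZ^k$ is \emph{$s$-spanned} if $A \cap Q$ percolates in $Q$ with threshold $s$.

Let $Q_0 \subset Q_1 \subset \cdots$ be the boxes in $\ZZ^k$ obtained from a single vertex by lengthening the sides one unit at a time, in cyclic order. We call copies of these boxes \emph{balanced}. For $k \ge 2$, the face $F_i = Q_{i+1} \setminus Q_i$ is a copy of a balanced box in $\ZZ^{k-1}$, and
\begin{equation}\label{boxes}
|Q_{i+1}| \le 2|Q_i|, \qquad |F_i|^2 \ge |Q_i| \ge i+1, \qquad \log |Q_i| \ge \frac{k}{2} \log\Big( 1 + \frac{i}{k} \Big).
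\end{equation}
For the last inequality, note that $|Q_i| = 2^i$ if $i \le k$, and that otherwise every side has length at least $\lfloor 1 + i/k \rfloor \ge \sqrt{1 + i/k}$.

\begin{defn}
The pair $(k,s)$ is \emph{$K$-good} if every balanced box $Q \subset \ZZ^k$ is $s$-spanned with probability at least $e^{-K}$, and with probability at least $1 - \exp(-(\log |Q|)^2/K)$ when $\log |Q| \ge K$.
\end{defn}

A $K$-good pair is also $K'$-good for all $K' \ge K$. If $(d,r)$ is $(d \log n)$-good, then $p_c([n]^d,r) \le p$.

\begin{lemma}\label{grow}
Let $k \ge d/2$, $s \ge 2$ and $K \ge 4$. If $(k-1,s-1)$ is $K$-good, then $(k,s)$ is $G^{-1}(32K)$-good.
\end{lemma}

\begin{proof}
Set $b = k(e^{16K/k} - 1)$ and $K' = b^2$. Then $b \ge 16K$, and $K' \le G^{-1}(32K)$ because $b$ decreases with $k$. We show that $(k,s)$ is $K'$-good.

The box $Q_m$ is $s$-spanned if $Q_0 \subset A$ and each of $F_0, \dots, F_{m-1}$ is $(s-1)$-spanned. These events are independent, and each has probability at least $e^{-K}$. If $i \ge b$, then $\log |F_i| \ge 4K$ by~\eqref{boxes}, so $F_i$ fails to be $(s-1)$-spanned with probability at most $|F_i|^{-4} \le (i+1)^{-2}$. Hence every balanced box in $\ZZ^k$ is $s$-spanned with probability at least
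$$e^{-K(b+2)}/2 \; \ge \; e^{-2Kb} \; \ge \; e^{-K'/8}.$$

Now let $Q = Q_m$, and suppose that $v := \log |Q| \ge K'$. Choose $\ell$ maximal with $|Q_\ell| \le |Q|^{1/4}$, so that $|Q_\ell| \ge |Q|^{1/5}$. Since $\lfloor y/z \rfloor \ge y/z^2$ for integers $y \ge z \ge 1$, the box $Q$ contains at least $|Q|/|Q_\ell|^2 \ge e^{v/2}$ disjoint translates of $Q_\ell$.

Suppose that one of these is $s$-spanned, and that every translate of $F_i$ in $Q$ is $(s-1)$-spanned, for each $\ell \le i < m$. Then $Q$ is $s$-spanned, since a translate of $Q_i$ in $Q$ can always be extended, on one side or the other, to a translate of $Q_{i+1}$ in $Q$. There are at most $|Q|^2$ of these faces, and each has $\log |F_i| \ge v/10 \ge K$. As $v \ge K' \ge 1024K$, the probability that $Q$ is not $s$-spanned is at most
$$\exp\big( - e^{v/2 - K'/8} \big) + \exp\Big( 2v - \frac{v^2}{100K} \Big) \; \le \; 2\exp\Big( - \frac{8v^2}{K'} \Big) \; \le \; \exp\Big( - \frac{v^2}{K'} \Big). \qedhere$$
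\end{proof}

\begin{prop}\label{dropupper}
$p_c([n]^d,r) \le \exp( 2 - \Lambda/2048 )$.
\end{prop}

\begin{proof}
Let $L = \Lambda/2048 - 2$, which we may assume to be positive, and set $p = e^{-L}$ and $K_1 = 2L + 4$. A box is $1$-spanned as soon as it meets $A$. If $v = \log |Q| \ge K_1$ then $p|Q| \ge e^{v/2 + 2} \ge v^2$, and it follows that $(d-r+1,1)$ is $K_1$-good. By Lemma~\ref{grow}, the pair $(d,r)$ is $K_r$-good, where $K_{j+1} = G^{-1}(32K_j)$. Lemma~\ref{stable}$(b)$ gives $G^{(r-1)}(K_r) \le 32^2 K_1 = \Lambda$, and so $K_r \le d \log n$.
\end{proof}

When $p$ is larger, the recursion can be started at a higher threshold. For this we use a Peierls argument along a path of healthy vertices; a similar one appears in~\cite{KP}.

\begin{lemma}\label{path}
Let $1 \le s \le k/2$, and suppose that
$$\eta \; := \; (1-p) \, \Pr\big( \Bin(k,p) < s \big) \; \le \; e^{-36} (2k)^{-3}.$$
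If $Q \subset \ZZ^k$ is a balanced box whose shortest side has length $a \ge 2$, then $Q$ is $s$-spanned with probability at least $1 - e^{-ka}$.
\end{lemma}

\begin{proof}
Suppose that $x_0 \in Q$ is never infected. In each coordinate, choose an end of the corresponding side of $Q$ at distance at least $a/3$ from $x_0$. If a never-infected vertex can move towards the chosen ends in at least $s$ coordinates, then one of these moves leads to another never-infected vertex. We thus obtain a monotone path $x_0, x_1, \dots$ of such vertices, which reaches the chosen end in at least $k/2$ coordinates, and so has length at least $ka/6$.

Let $q = \lceil ka/18 \rceil$. The vertices $x_0, x_3, \dots, x_{3q-3}$ have disjoint closed neighbourhoods. Each of them lies outside $A$, and has fewer than $s$ neighbours in $A$ among its $k$ or more neighbours in $Q$. Since $|Q| \le e^{ka}$, the probability that such a path exists is at most $e^{ka} (2k)^{3q} \eta^q \le e^{-ka}$.
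\end{proof}

\begin{prop}\label{mfupper}
$p_c([n]^d,r) \le 1 - e^{-36}$, and $p_c([n]^d,r) = O\big( (\sigma + \log d)/d \big)$.
\end{prop}

\begin{proof}
The first bound follows from Lemma~\ref{path} with $(k,s) = (d,r)$, since for this value of $p$ we have $\eta \le e^{-36} 2^d e^{-18d}$.

For the second, let $p = C(\sigma + \log d)/d$, where $C$ is a large constant. We may assume that $p < 1$, and hence that $d$ is large. Set
$$s = \min\big\{ r, \, \sigma + \lceil \log d \rceil \big\} \qquad \text{and} \qquad k = d - r + s,$$
and note that $k \ge \max\{ d/2, 2s \}$. By Chernoff's inequality, $\eta \le e^{-pk/8} \le d^{-C/16}$, so Lemma~\ref{path} applies. If $s = r$ we are done, so suppose that $s < r$.

We claim that $(k,s)$ is $e^d$-good. A balanced box with a side of length $1$ has at most $2^d$ vertices, and all of them lie in $A$ with probability at least $\exp(-e^d)$. For the other boxes we use Lemma~\ref{path}, noting that $(\log |Q|)^2 \le k^2 \log^2(a+1) \le k^2 a$.

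Now $G^{-1}(32K) \le e^K$ for $K \ge e^d$. Applying Lemma~\ref{grow} $r-s$ times, we see that $(d,r)$ is $K$-good, where $K$ is obtained from $d$ by exponentiating $r-s+1$ times. Since $r - s \le \log^* n - \log d$, we have
$$\log^*(e^K) \; = \; r - s + 2 + \log^* d \; < \; \log^* n.$$
Thus $K < \log n$, and so $p_c([n]^d,r) \le p$.
\end{proof}

\section{A lower bound on the critical probability}\label{lowersec}

In this section we need only assume that $2 \le r \le d$. Theorem~\ref{clusters} takes us as far as clusters of probability $e^{-100 d \log d}$. Beyond this point the droplets are long enough to be cut into slabs, and a crude form of the argument of Cerf and Cirillo~\cite{CC} suffices. Koval and Peres~\cite{KP} use a related step that is also uniform in $d$.

\begin{lemma}\label{slabs}
Let $K \ge 100 d \log d$ and $K' = e^{K/8d}$. Then $K' \ge K^2$ and $G(K') \ge K/20$.

Moreover, let $A$ be $L$-sparse and let $s \ge 1$. Suppose that each box $Q$ contains an $s$-cluster of width at least $K^2$ with probability at most $|Q|e^{-K}$. Then each box $Q$ contains an $(s+1)$-cluster of width at least $K'^2$ with probability at most $|Q|e^{-K'}$.
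\end{lemma}

\begin{proof}
Since $100 d \log d \le d^6$, we have $K/\log K \ge 16d$, and so $K' \ge K^2$. Also $G(K') \ge K/16 - d \log d \ge K/20$.

Set $R = \lceil K^2 \rceil$ and $\ell = \lceil K'^2 \rceil$, and suppose that $Q$ contains an $(s+1)$-cluster of width at least $\ell$. Consider its shortest initial segment that has a component $S$ of width at least $\ell$, and let $x$ be the last vertex of this segment. Then $S$ is an $(s+1)$-cluster, it lies in the cube $x + [-\ell,\ell]^d$, and it meets $\ell+1$ consecutive layers of this cube in some direction. There are at most $d(\ell+1)|Q|$ choices for $x$, the direction and the layers.

Among these layers we can fit $\lfloor (\ell+1)/(R+3) \rfloor \ge K'/3$ slabs of the cube, each consisting of $R+1$ layers, at pairwise distance at least $3$. For each slab, some component of its intersection with $S$ meets both end layers. This component is an $s$-cluster, by Observation~\ref{restrict} applied with $Z$ the set of vertices of $S$ outside the slab. The slabs contain such clusters independently, each with probability at most $(2\ell+1)^d e^{-K} \le e^{-K/2}$. The total probability is therefore at most $d(\ell+1)|Q| e^{-KK'/6} \le |Q| e^{-K'}$.
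\end{proof}

\begin{thm}\label{lower}
There is an absolute constant $C_1$ such that if $A$ is $L$-sparse and $L \ge C_1(\Lambda + \log d)$, then $A \cap [n]^d$ percolates in $[n]^d$, with threshold $r$, with probability at most $n^{-d}$.
\end{thm}

\begin{proof}
Let $K_1, \dots, K_T$ be given by Theorem~\ref{clusters}, and set $K_{j+1} = e^{K_j/8d}$ for $j \ge T$. By Lemma~\ref{slabs}, the inequality in~\eqref{Kgrowth} now holds for all $j$. Since $\sum_j (j+1)^2/2^{j-1}$ converges, Lemma~\ref{stable}$(a)$ gives $L = O(G^{(r-1)}(K_r))$. If $C_1$ is large, it follows that
$$G^{(r-1)}(K_r) \; \ge \; 2\Lambda \; \ge \; G^{(r-1)}(2d \log n),$$
and so $K_r \ge 2d \log n$. Let $s \le r$ be minimal with $K_s \ge 2d \log n$. If percolation occurs, then $[n]^d$ is an $s$-cluster of diameter $d(n-1)$ and width $n-1$.

If $s \le T$, then by Theorem~\ref{clusters} this has probability at most
$$n^d \exp\big( - \min\{ Ld(n-1)/10, \, K_s \} \big) \; \le \; n^{-d}.$$
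Suppose instead that $s > T$. By Theorem~\ref{clusters}, the hypothesis of Lemma~\ref{slabs} holds for $T$-clusters with $K = K_T$. Applying the lemma repeatedly, we see that $[n]^d$ contains an $s$-cluster of width at least $K_s^2$ with probability at most $n^d e^{-K_s} \le n^{-d}$. But $K_s^2 = e^{K_{s-1}/4d} \le \sqrt{n}$ by the minimality of $s$. In particular $n$ is large, so $K_s^2 \le n-1$, and we are done.
\end{proof}

When $\sigma$ is large, we apply Theorem~\ref{lower} to the set of vertices with unusually many neighbours in $A$. The idea of lowering the threshold in the first step comes from~\cite{maj}.

\begin{prop}\label{mflower}
There is an absolute constant $C_2$ such that if $\sigma \ge C_2 \log^2 d$, then $p_c([n]^d,r) \ge \sigma/(100d)$.
\end{prop}

\begin{proof}
Let $A \subset [n]^d$ be random with density $p = \sigma/(100d)$. Let $A^*$ be the set of vertices of $[n]^d$ with at least $\sigma/2$ neighbours in $A$, and set $r' = r - \lfloor \sigma/2 \rfloor$. By induction on the time of infection, $[A]_r \setminus A \subset [A^*]_{r'}$. Moreover, each vertex of $A \setminus A^*$ has at least $d - \lfloor \sigma/2 \rfloor \ge r'$ neighbours in $[n]^d \setminus A$. So if $A$ percolates with threshold $r$, then $A^*$ percolates with threshold $r'$.

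\medskip
\noindent\underline{Claim}: $A^*$ is $L$-sparse, where $L = \sigma/(96 \log d)$.

\begin{proof}[Proof of claim]
The independence condition is clear. Let $|W| = m \le d^6$, and write $d_W(u)$ for the number of neighbours of $u$ in $W$. Set $D = 24 \log d$, let $B$ be the set of vertices $u$ with $d_W(u) > D$, and let $E = \sum_{u \in B} d_W(u)$.

Any $N$ vertices of a hypercube span at most $\frac{1}{2} N \log_2 N$ edges~\cite{Hart}. The same holds in $\ZZ^d$, since the functions $\chi_h$ embed each box in a hypercube. As $|W \cup B| \le d^8$, it follows that
$$E \; \le \; 12 (m + |B|) \log d \; \le \; Dm/2 + E/2,$$
and so $E \le Dm$. Thus, if $W \subset A^*$, then
$$X \; := \; \sum_{u \in A \setminus B} d_W(u) \; \ge \; \sigma m/2 - Dm \; \ge \; \sigma m/3.$$
Now $X$ is a sum of independent terms in $[0,D]$, with $\Ex X \le 2dpm$. Hence $\Ex\, e^{X/D} \le e^{2\Ex X/D} \le e^{\sigma m/25D}$, and Markov's inequality gives $\Pr(W \subset A^*) \le e^{-\sigma m/4D}$.
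\end{proof}

By~\eqref{Granges} and induction, $G^{(i-1)}(d \log n) \le d \max\{\log_{(i)} n, 2\}$ for $1 \le i \le \log^* n$. Since $r' \ge \log^* n + \sigma/2$ and $G(y) \le \sqrt{y}$, it follows that $G^{(r'-1)}(d \log n) \le 2$. If $C_2$ is large then $L \ge C_1(2 + \log d)$, so by Theorem~\ref{lower} the set $A^*$ percolates with threshold $r'$ with probability at most $n^{-d} < 1/2$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{main}]
Write $p_c = p_c([n]^d,r)$, and note that $d/\sigma \ge 2$. Since $\sigma + \log d \le 2\sqrt{\sigma d}$, Propositions~\ref{dropupper} and~\ref{mfupper} give
$$\log \frac{1}{p_c} \; \ge \; \max\left\{ e^{-36}, \;\; \frac{\Lambda}{2048} - 2, \;\; \frac{1}{2} \log \frac{d}{\sigma} - O(1) \right\},$$
which implies the first inequality. For the second, observe that a set whose elements are chosen independently with probability $e^{-L}$ is $L$-sparse. So Theorem~\ref{lower} gives $\log(1/p_c) \le C_1(\Lambda + \log d)$. This suffices if $\sigma < C_2 \log^2 d$, because then $\log d = O(\log(d/\sigma))$. Otherwise, Proposition~\ref{mflower} gives $\log(1/p_c) \le \log(100d/\sigma) = O(\log(d/\sigma))$.
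\end{proof}

\begin{proof}[Proof of Corollaries~\ref{fixedr} and~\ref{cube}]
By~\eqref{Gbasic} and~\eqref{Granges}, if $y \le d^2$ then
\begin{equation}\label{roots2}
y^{1/2^i}/4 \; \le \; G^{(i)}(y) \; \le \; y^{1/2^i}
\end{equation}
for every $i$. Taking $y = d \log 2$ gives Corollary~\ref{cube}, since $\sigma = r-1$ when $n = 2$.

Under the hypotheses of Corollary~\ref{fixedr}, it follows from~\eqref{Granges} and Lemma~\ref{stable}$(a)$ that
$$\frac{d \log_{(j)} n}{16} \; \le \; G^{(j-1)}(d \log n) \; \le \; d \log_{(j)} n.$$
If $j < r$, the right-hand side is at most $d^2$, and we apply~\eqref{roots2} with $i = r-j$. Thus $\Lambda$ has order $(d \log_{(j)} n)^{1/2^{r-j}}$, and for fixed $r$ this dominates $\log d$.
\end{proof}

\section{Open problems}\label{probsec}

Theorem~\ref{main} says nothing about the constant in the exponent. On the hypercube this constant is known only for $r = 2$, by~\cite{BB}.

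\begin{prob}
For fixed $r \ge 3$, does $d^{-1/2^{r-1}} \log p_c([2]^d,r)$ converge as $d \to \infty$? If so, find the limit.
\end{prob}

Propositions~\ref{mfupper} and~\ref{mflower} show that $p_c$ itself has order $\sigma/d$ once $\sigma \ge C_2 \log^2 d$. Just above the transition in Corollary~\ref{cube}, however, we do not know the correct power of $d$.

\begin{prob}
Determine $\log p_c([2]^d,r)$ asymptotically when $r = \log_2(\log d/\log\log d) + O(1)$.
\end{prob}

Finally, each application of Lemma~\ref{grow} uses up one dimension, whereas Lemma~\ref{slabs} takes no account of this. The difference is harmless when $r \le d/2$, but it matters when $r$ is close to $d$ and $n$ is a tower of height close to $d$.

\begin{prob}
Determine the order of $\log(2/p_c([n]^d,r))$ when $d/2 < r \le d$ and $\log^* n > d/4$.
\end{prob}

\section*{Appendix A: Proof of the technical lemma}

We prove Lemma~\ref{tech} by a recursion similar to those used for the Kruskal--Katona theorem. Since $X$ is an arbitrary set, we must first decide how to split it. We do so using the function $\mu$ below, which is modelled on the rank function of a union of matroids~\cite{Ed}.

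\begin{lemma}\label{split}
Let $N \ge 8$, and let $V$ be an $N$-spread space of functions on $X$, of dimension $a \ge 1$. Then there are a subspace $U \subset V$ and a set $X' \subset X$ such that $\dim U \le 7a/8$, the space $V' = V|_{X'}$ is $(N/8)$-spread and has dimension $a - \dim U$, and
$$\dim V^+ \; \ge \; \dim (V')^+ + \max\big\{ a/2, \, \dim U^+ \big\}.$$
\end{lemma}

\begin{proof}
For $Y \subset X$, define
$$\mu(Y) \; := \; \min_{U \subset V} \Big( |Y \cap \supp U| + N(a - \dim U) \Big).$$
Since $V$ is $N$-spread, $\mu(X) = Na$. Taking $U$ to be $V$, or the subspace vanishing on $Y$, shows that $\mu(Y) \le |Y|$ and $\mu(Y) \le N \dim V|_Y$. By intersecting two minimizing subspaces, we see that $\mu(Y \cup Y') \le \mu(Y) + \mu(Y')$.

Start with $Y = X$. While $\mu(Y) > Na/2$, the set $Y$ has at least two vertices, so some wall divides it into two non-empty parts. Keep a part on which $\mu$ is larger, and discard the other. Let $X_1, \dots, X_q$ be the discarded parts, in order, and let $Y$ be the set left at the end. By subadditivity, $Na/4 < \mu(Y) \le Na/2$, and
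$$\sum_{i=1}^q \dim V|_{X_i} \; \ge \; \frac{1}{N} \sum_{i=1}^q \mu(X_i) \; \ge \; \frac{a}{2}.$$
If $h$ is the wall used at step $i$, then one of $(t - c_h)\chi_h$ and $(t - c_h)(1 - \chi_h)$ equals $t - c_h$ on $X_i$ and vanishes on $X_{i+1} \cup \dots \cup X_q \cup Y$. Call this function $g_i$, and note that $g_i \in \P_1$. The space $g_i V$ vanishes on $X_{i+1} \cup \dots \cup X_q \cup Y$, and its restriction to $X_i$ has dimension $\dim V|_{X_i}$. By triangularity, the functions in $V^+$ that vanish on $Y$ form a space of dimension at least $a/2$.

Apply Lemma~\ref{prune} to $Y$, with $N/8$ in place of $N$, to obtain $U$ and $X' = Y \setminus \supp U$. Then
$$Na/4 \; < \; \mu(Y) \; \le \; Na/8 + N(a - \dim U),$$
so $\dim U \le 7a/8$. Finally, restriction to $X'$ maps $V^+$ onto $(V')^+$. Its kernel contains $U^+$, and it also contains every function in $V^+$ that vanishes on $Y$.
\end{proof}

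\begin{proof}[Proof of Lemma~\ref{tech}]
Since $V \subset V^+$, we may assume that $\nu > 1000J^2$ and $V \ne 0$. Set
$$b = \frac{\nu}{125J^2}, \qquad \ell_0 = \lfloor \nu/3 \rfloor, \qquad \gamma = \frac{b}{4\ell_0}, \qquad \beta = \frac{b}{\log b},$$
and note that $8 \le b \le \ell_0$, so $\gamma \le 1/4$.

\medskip
\noindent\underline{Claim}: Let $0 \le \ell \le \ell_0$ be an integer. Every $8^\ell$-spread space $V$ of dimension $a \ge 1$ satisfies $\dim V^+ \ge \gamma a (\ell - \beta \log a)$.

\begin{proof}[Proof of claim]
We use induction on $\ell + a$. The case $\ell = 0$ is trivial, so let $\ell \ge 1$. Apply Lemma~\ref{split} with $N = 8^\ell$, and write $\dim U = ua$. The induction hypothesis, applied to $V'$, gives
$$\dim (V')^+ \; \ge \; \gamma (1-u) a \big( \ell - 1 - \beta \log((1-u)a) \big).$$
If $u \le 1/b$, then the right-hand side is at least
$$\gamma a (\ell - \beta \log a) - \gamma a - \gamma u a \ell \; \ge \; \gamma a (\ell - \beta \log a) - a/2,$$
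and the claim follows from Lemma~\ref{split}.

Otherwise $1/b < u \le 7/8 \le 1 - 1/b$. The subspace $U$ is $8^\ell$-spread and has dimension less than $a$, so $\dim U^+ \ge \gamma u a (\ell - \beta \log(ua))$. Adding the two bounds, we obtain
$$\dim V^+ \; \ge \; \gamma a \big( \ell - \beta \log a - 1 + \beta H(u) \big),$$
where $H(u) = - u \log u - (1-u) \log(1-u)$. But $H(u) \ge H(1/b) \ge 1/\beta$, so the claim holds in this case too.
\end{proof}

Now let $V$ be as in the lemma, and let $a = \dim V$. Then $V$ is $8^{\ell_0}$-spread. Since $125J^2 \le 8^{4J-1} \le b^{4J-1}$, we have $\log a \le J \log \nu \le 4J^2 \log b$, and hence $\beta \log a \le 4\nu/125 \le \ell_0/2$. The claim now gives
$$\dim V^+ \; \ge \; \frac{\gamma a \ell_0}{2} \; = \; \frac{ba}{8} \; = \; \frac{\nu a}{1000J^2},$$
as required.
\end{proof}

\end{document}
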